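\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Cal}{\mathcal{C}}
\newcommand{\Sp}{\mathcal{S}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Endpoint estimates for the Beltrami equation]{From mixed inequalities to critical exponents: endpoint estimates for the Beltrami equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^r$ estimate for the Beltrami equation $f_{\bar z}=\mu f_z+h$, $|\mu|\le k<1$, is known to hold for all such $\mu$ exactly when $1+k<r<1+1/k$. We settle the two critical cases by proving
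\[\|Df\|_{L^{r,\infty}}\le C\|h\|_{L^{r,1}},\qquad r\in\{1+k,\ 1+1/k\}.\]
This holds in the plane and, under a Dirichlet condition for $\Re f$, in every bounded convex domain, with $C$ depending only on $k$. Both estimates come from a rearrangement inequality that is best possible. The proof rests on a mixed inequality of Sawyer type for a measure that is not assumed to be doubling.

As applications, we obtain endpoint Meyers estimates up to the boundary in convex domains, and a sharp form of the Petermichl--Volberg theorem on weakly quasiregular maps.
\end{abstract}

\maketitle

\section*{Introduction}

How integrable is the gradient of a solution to an elliptic equation whose coefficients are only measurable? In the plane this classical question reduces to the Beltrami equation
\begin{equation}\label{eq:B}
f_{\bar z}=\mu f_z+h,\qquad |\mu|\le k.
\end{equation}
Throughout the paper $0<k<1$, $|Df|=|f_z|+|f_{\bar z}|$, and
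\[K=\frac{1+k}{1-k},\qquad q=1+k=\frac{2K}{K+1},\qquad p=1+\frac1k=\frac{2K}{K-1}.\]
Thus $q<2<p$ and $1/p+1/q=1$.

The work of Bojarski \cite{Boj} and Meyers \cite{Mey} gives the estimate
\begin{equation}\label{eq:Lr}
\|Df\|_{L^r}\le C\|h\|_{L^r}
\end{equation}
for $r$ close to $2$. Astala's area distortion theorem \cite{Ast} identified the critical exponent: $W^{1,2}_{loc}$ solutions of the homogeneous equation have their gradient locally in $L^{p,\infty}$. Leonetti and Nesi \cite{LN} carried this over to equations in divergence form. Astala, Iwaniec and Saksman \cite{AIS} then proved \eqref{eq:Lr} in $\C$ for all $q<r<p$, that is, they showed that $I-\mu S$ is invertible on these spaces, where $S$ is the Beurling transform. The estimate fails for $r=q$ and for $r=p$, and both exponents are sharp even for isotropic equations \cite{AFS}.

The borderline was studied by Petermichl and Volberg \cite{PV}. Their linear weighted bound for $S$ controls the growth of the constant in \eqref{eq:Lr} near the ends of the range. It also implies, as foreseen in \cite{AIS}, that $W^{1,q}_{loc}$ solutions of the homogeneous equation are quasiregular (see \cite[Chapter 14]{AIM}). These results leave open which estimate replaces \eqref{eq:Lr} \emph{at} the critical exponents, and we know of no answer in the literature. There is also the question of the boundary. For the Laplacian, convexity of the domain suffices to keep the whole range of exponents \cite{Fr}, and one may ask whether the same happens for measurable coefficients.

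Our method comes from another subject. Sawyer \cite{Saw} proved on the line that, for $u,v\in A_1$,
\[uv\left(\left\{\frac{M(gv)}{v}>t\right\}\right)\le\frac Ct\int|g|\,uv.\]
The difficulty in such \emph{mixed} inequalities is that $uv$ need not be doubling, or even locally integrable. Cruz-Uribe, Martell and P\'erez \cite{CMP} extended the result to $\mathbb{R}^n$ and to singular integrals, and Li, Ombrosi and P\'erez \cite{LOP} to $v\in A_\infty$. Berra \cite{Berra} adapted the argument of \cite{LOP} to Orlicz maximal operators and measures of the form $uv^r$. In his scheme the cubes are sorted by the size of the average of $v$, each class is reduced to principal cubes through the $A_\infty$ condition, and on these cubes the product $gv$ is split so as to leave a power of $v$ next to $g$.

Mixed inequalities in Lorentz spaces were obtained by P\'erez and Roure-Perdices \cite{PR} when the underlying measure belongs to $A_\infty$. A link with changes of variables goes back to B\'ekoll\'e \cite{Bek} and was developed in \cite{GW,GSSW}, where weak type bounds for the Bergman projection of a domain are reduced to mixed inequalities in the disc.

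\medskip

We use the scheme just described to answer both questions. Let $g^*$ be the decreasing rearrangement of $|g|$, and let $g^{**}(t)=t^{-1}\int_0^tg^*$. The answer involves the Calder\'on operator
\[\Cal H(t)=\int_0^\infty\Theta\left(\frac\tau t\right)H(\tau)\,\frac{d\tau}{\tau},\qquad\Theta(x)=\min\{x^{1/q},x^{1/p}\}.\]

\begin{theorem}\label{thm:main}
Let $\Omega$ be a bounded convex domain or the whole plane. Let $f\in W^{1,2}_{loc}(\Omega)$ have $Df\in L^2(\Omega)$, and if $\Omega$ is bounded assume that $\Re f\in W^{1,2}_0(\Omega)$. If $h\in L^2(\Omega)$ and
\[|f_{\bar z}|\le k|f_z|+|h|\quad\text{a.e. in }\Omega,\]
then
\begin{equation}\label{eq:main}
(Df)^{**}(t)\le C\,\Cal h^*(t)\qquad\text{for every }t>0,
\end{equation}
where $C$ depends only on $k$. In particular,
\begin{equation}\label{eq:ends}
\|Df\|_{L^{q,\infty}}\le C\|h\|_{L^{q,1}}\qquad\text{and}\qquad\|Df\|_{L^{p,\infty}}\le C\|h\|_{L^{p,1}}.
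\end{equation}
\end{theorem}

As in \cite{AIS}, we first remove $\mu$ by a quasiconformal change of variables. What remains is a Sawyer operator $g\mapsto T(gv)/v$ acting on the measure $v^2\,dx$, where $v^2$ is a Jacobian. In long thin domains this measure is not uniformly doubling, and this is where the ideas of \cite{LOP,Berra} are needed. We borrow the method of those papers, but none of their statements.

Inequality \eqref{eq:main} can be reversed, with one fixed coefficient.

\begin{theorem}\label{thm:sharp}
Let $\mu(z)=-kz/\bar z$, and let $H\in L^2(0,\infty)$ be nonnegative and nonincreasing. For $i=1,2$ there is a solution $f_i$ of \eqref{eq:B} in $\C$, with $Df_i\in L^2$ and with a datum of modulus $H(\pi|z|^2)$, such that
\[(Df_1)^*+(Df_2)^*\ge\tfrac12\,\Cal H.\]
\end{theorem}

Together the two theorems determine every rearrangement invariant estimate.

\begin{corollary}\label{cor:ri}
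Let $X$ and $Y$ be rearrangement invariant Banach function spaces over $(0,\infty)$. An estimate $\|(Df)^*\|_Y\le C\|h^*\|_X$ holds for all pairs $(f,h)$ as in Theorem~\ref{thm:main} if and only if $\|\Cal H\|_Y\le C'\|H\|_X$ for all nonnegative nonincreasing $H\in L^2$. In particular, for $r\in\{q,p\}$ and $1\le a,b\le\infty$, the estimate $\|Df\|_{L^{r,b}}\le C\|h\|_{L^{r,a}}$ holds only when $a=1$ and $b=\infty$.
\end{corollary}

The first application concerns equations in divergence form. Let $\mathbf a:\Omega\times\mathbb{R}^2\to\mathbb{R}^2$ be a Carath\'eodory function such that
\begin{equation}\label{eq:ell}
|\xi|^2+|\mathbf a(x,\xi)|^2\le\left(K+\frac1K\right)\mathbf a(x,\xi)\cdot\xi.
\end{equation}
For example, $\mathbf a(x,\xi)=A(x)\xi$ is admissible if $A$ is symmetric with eigenvalues in $[1/K,K]$.

\begin{theorem}\label{thm:pde}
Let $\Omega$ be a bounded convex domain, let $\mathbf g\in L^2(\Omega,\mathbb{R}^2)$, and let $V$ be either $W^{1,2}_0(\Omega)$ or $W^{1,2}(\Omega)$. If $u\in V$ and
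\[\int_\Omega\mathbf a(x,\nabla u)\cdot\nabla\varphi=\int_\Omega\mathbf g\cdot\nabla\varphi\qquad\text{for all }\varphi\in V,\]
then $(\nabla u)^{**}\le C\,\Cal\mathbf g^*$, with $C$ depending only on $K$. In particular, $\|\nabla u\|_{L^{r,\infty}}\le C\|\mathbf g\|_{L^{r,1}}$ for $r=2K/(K\pm1)$.
\end{theorem}

The second one locates the threshold for the regularity of weakly quasiregular maps.

\begin{theorem}\label{thm:wqr}
Let $\Omega\subseteq\C$ be open, and let $f\in W^{1,1}_{loc}(\Omega)$ satisfy $|f_{\bar z}|\le k|f_z|$ a.e. Suppose that for every closed disc $B\subset\Omega$,
\begin{equation}\label{eq:tail}
\liminf_{t\to\infty}\ t^{q-1}\int_{B\cap\{|Df|>t\}}|Df|=0.
\end{equation}
Then $f\in W^{1,2}_{loc}(\Omega)$, so $f$ is $K$-quasiregular. Condition \eqref{eq:tail} holds if $|B\cap\{|Df|>t\}|=o(t^{-q})$, and also if $|Df|^q/\log(e+|Df|)$ is integrable on $B$.
\end{theorem}

\begin{remark}
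Some comments will place these results among the earlier ones.
\begin{itemize}
\item For $\Omega=\C$, \eqref{eq:ends} shows that $(I-\mu S)^{-1}$ is of restricted weak type at both critical exponents. By Corollary~\ref{cor:ri}, weak type fails at both.
\item By Minkowski's inequality, \eqref{eq:main} implies \eqref{eq:Lr} for $q<r<p$, with constant $C_k/((r-q)(p-r))$. In the plane this is the bound that follows from \cite{AIS,PV}. To our knowledge, in convex domains it is new with a constant independent of the domain.
\item Convexity cannot simply be dropped. In a sector of opening $\alpha\pi>\pi$, the function $\rho^{1/(\alpha K)}\sin(\theta/\alpha)$ vanishes on the sides and solves a homogeneous equation satisfying \eqref{eq:ell}. Its gradient is not in $L^{p,\infty}$ near the vertex.
\item When $\Omega=\C$ the weight $v^2$ belongs to $A_\infty$, and the methods of \cite{PR} could replace ours. For a strip, which is a limit of long rectangles, and for $\mu=0$, the weight is a multiple of $|1-w^2|^{-2}$ and is not integrable.
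\item Theorem~\ref{thm:wqr} contains the $W^{1,q}_{loc}$ result of \cite{PV}. The little $o$ cannot be changed to a big $O$: the well-known map $\bar z|z|^{-1-1/K}$ satisfies the distortion inequality, has $Df\in L^{q,\infty}$, and is not in $W^{1,2}_{loc}$.
\item We do not determine the best dependence of $C$ on $k$.
\end{itemize}
\end{remark}

The notation and the known results we rely on are collected in \S~\ref{sec:prelim}, and three lemmas are proved in \S~\ref{sec:aux}. The mixed inequality, Theorems~\ref{thm:main} and~\ref{thm:sharp} and Corollary~\ref{cor:ri} are proved in \S~\ref{sec:main}. The two applications occupy \S~\ref{sec:appl}.

\section{Preliminaries and definitions}\label{sec:prelim}

The notation $A\lesssim B$ stands for $A\le CB$, where $C$ depends only on $k$ unless something else is said. For a weight $v$ we write $v(E)=\int_Ev$, $v^2(E)=\int_Ev^2$ and $v_E=v(E)/|E|$. Functions defined on a subset of $\C$ are extended by zero when rearranged. We refer to \cite{BS} for Lorentz spaces and rearrangements, and we use
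\[\|g\|_{L^{r,1}}=\int_0^\infty\tau^{1/r}g^*(\tau)\frac{d\tau}\tau,\qquad\|g\|_{L^{r,\infty}}=\sup_{t>0}t^{1/r}g^*(t),\qquad g^{**}(t)=\frac1t\sup_{|F|\le t}\int_F|g|.\]
Since $\Theta(x)\le x^{1/r}$ for $r\in\{q,p\}$, \eqref{eq:ends} follows at once from \eqref{eq:main}. Moreover $\Theta(x)\ge x$ on $(0,1)$ and $x\Theta'(x)\le\Theta(x)$. Hence, by Fubini's theorem,
\begin{equation}\label{eq:layer}
h^{**}(t)\le\Cal h^*(t),\qquad\int_0^\infty\Theta\left(\frac{|\{|h|>\lambda\}|}{t}\right)d\lambda\le\Cal h^*(t).
\end{equation}

The following facts on $K$-quasiconformal maps can be found in \cite[Chapters 3, 5 and 13]{AIM}. We denote by $J$ the Jacobian and by $\D$ the unit disc.
\begin{enumerate}
\item[(Q1)] Let $\Omega$ be bounded and simply connected, $x_0\in\Omega$ and $|\mu|\le k$. There is a $K$-quasiconformal map $\Psi$ of $\D$ onto $\Omega$ with $\Psi(0)=x_0$ whose inverse has Beltrami coefficient $\mu$. Equivalently, $\Psi_{\bar w}=-(\mu\circ\Psi)\overline{\Psi_w}$.
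\item[(Q2)] The change of variables formula holds for such maps, and $J>0$ a.e. Composition with them preserves $W^{1,2}_{loc}$, obeys the chain rule and changes the Dirichlet integral by a factor at most $K$. Between bounded domains it therefore preserves $W^{1,2}_0$.
\item[(Q3)] A $K$-quasiconformal map of $\D$ onto itself fixing $0$ extends, by reflection, to a $K$-quasiconformal map of $\C$.
\item[(Q4)] Let $G$ be $K$-quasiconformal in $\C$, and let $B$ be a disc with center $w_0$. Then $G(B)$ lies in a disc $D$ with center $G(w_0)$ and $|D|\lesssim|G(B)|$. Furthermore,
\begin{equation}\label{eq:area}
\left(\frac{|E|}{|B|}\right)^K\lesssim\frac{|G(E)|}{|G(B)|}\qquad\text{for measurable }E\subseteq B.
\end{equation}
\end{enumerate}
Inequality \eqref{eq:area} is the area distortion theorem of \cite{Ast}, applied to $G^{-1}$ and written in scale invariant form.

We also use Koebe's distortion theorem: if $\psi$ is univalent in $\D$, then $|\psi'|$ is comparable to $|\psi'(z_0)|$, with absolute constants, on the disc $|z-z_0|\le(1-|z_0|)/2$.

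A countable family $\Sp$ of sets of finite positive measure is called \emph{$\eta$-sparse} if any two of its members are disjoint or nested, and if there are pairwise disjoint sets $E_Q\subseteq Q$ with $|E_Q|\ge\eta|Q|$. The associated operator is
\[\mathcal A_\Sp b=\sum_{Q\in\Sp}\left(\frac1{|Q|}\int_Q|b|\right)\chi_Q.\]
The Beurling transform and the Bergman projection of the disc are
\[Sb(w)=-\frac1\pi\,\mathrm{p.v.}\!\int_\C\frac{b(\zeta)}{(w-\zeta)^2}\,dA(\zeta),\qquad\Pi b(w)=\frac1\pi\int_\D\frac{b(\zeta)}{(1-w\bar\zeta)^2}\,dA(\zeta).\]
Both are bounded on $L^2$, and both are dominated by sparse operators, with absolute $C$ and $\eta$.
\begin{enumerate}
\item[(S1)] If $b$ is bounded and compactly supported, then $|Sb|\le C\sum_{i=1}^9\mathcal A_{\Sp_i}b$ a.e., where each $\Sp_i$ is an $\eta$-sparse family of squares from a dyadic grid \cite{CR,LeN}.
\item[(S2)] $|\Pi b|\le C(\mathcal A_{\mathcal B_1}b+\mathcal A_{\mathcal B_2}b)$, where $\mathcal B_1$ and $\mathcal B_2$ are the $\eta$-sparse families of Carleson boxes over two fixed dyadic grids of the circle, each including $\D$ itself. This holds because any $w,\zeta\in\D$ lie in one of these boxes with area at most $C|1-w\bar\zeta|^2$; compare \cite{PoR}.
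\end{enumerate}

Finally, put $s=(K+1)/2$, so that $1-1/s=k$. We write $v\in\mathcal R(\Sp,A)$ if $0<v(Q)<\infty$ and
\begin{equation}\label{eq:R}
\left(\frac{|E|}{|Q|}\right)^s\le A\,\frac{v(E)}{v(Q)}\qquad\text{for all }Q\in\Sp\text{ and measurable }E\subseteq Q.
\end{equation}
Over all cubes, this is the restricted weak type condition of Kerman and Torchinsky \cite{KT}.

\section{Auxiliary results}\label{sec:aux}

Convexity enters only through the first lemma.

\begin{lemma}\label{lem:convex}
Every bounded convex domain $\Omega$ has a conformal map $\psi$ from $\D$ onto it with the following property. Given a disc $D$ with center in $\D$ and radius $R$, there are $\kappa>0$ and a partition $\{L_j\}_{j\ge0}$ of $D\cap\D$ such that $|\psi'|\ge\kappa$ on $D\cap\D$ and
\[|L_j|\le C2^{-j}R^2,\qquad|\psi(L_j)|\le C(j+1)^2\kappa^2R^2.\]
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
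As $\Omega$ is bounded, the conformal radius $(1-|z|^2)|\psi'(z)|$ of any Riemann map attains a maximum. After composing with an automorphism of $\D$ we may assume that it does so at $0$, and then $\psi''(0)=0$.

By convexity, $P=1+z\psi''/\psi'$ has positive real part (see \cite{Pom}). Since $P=1+O(z^2)$, the Schwarz lemma gives $|(P-1)/(P+1)|\le|z|^2$. For $z=\rho e^{i\theta}$ it follows that
\[-\frac{2\rho}{1+\rho^2}\le\frac{\partial}{\partial\rho}\log|\psi'|=\frac{\Re P-1}{\rho}\le\frac{2\rho}{1-\rho^2}.\]
Thus, along each radius, $(1+\rho^2)|\psi'|$ is nondecreasing and $(1-\rho^2)|\psi'|$ is nonincreasing.

Let $z_0$ be the center of $D$. If $R\le(1-|z_0|)/2$, we take $L_0=D$ and apply Koebe's theorem. Otherwise let $\ell=\min\{3R,1\}$, so that $1-|z|\le\ell$ on $D\cap\D$. Put $z^\sharp=(1-\ell)z/|z|$, which means $z^\sharp=0$ if $\ell=1$.

For $z\in D\cap\D$ we have $|z^\sharp-z_0^\sharp|\le\ell/3$. With $\kappa_0=|\psi'(z_0^\sharp)|$, Koebe's theorem shows that $|\psi'(z^\sharp)|$ is comparable to $\kappa_0$ and that $|\psi(z^\sharp)-\psi(z_0^\sharp)|\le C\kappa_0\ell$. On the segment from $z^\sharp$ to $z$, the two monotonicity properties give
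\[\frac12|\psi'(z^\sharp)|\le|\psi'(\zeta)|\le\frac{2\ell}{1-|\zeta|}\,|\psi'(z^\sharp)|.\]
By the first inequality we can take $\kappa=c\kappa_0$. Integrating the second one, we find that $\psi$ maps the set
\[L_j=\{z\in D\cap\D:\ 2^{-j-1}\ell<1-|z|\le2^{-j}\ell\}\]
into a disc of radius $C(j+1)\kappa_0\ell$. Finally, $|L_j|\le C2^{-j}\ell R$ and $\ell\le3R$.
\end{proof}

Next we record the classical solution of the Schwarz problem in the disc. For $b\in L^2(\D)$, extended by zero, let
\[Tb=Sb-\Pi\bar b\qquad\text{on }\D.\]
The operator $T$ is real linear and bounded on $L^2(\D)$.

\begin{lemma}\label{lem:schwarz}
If $U\in W^{1,2}(\D)$ and $\Re U\in W^{1,2}_0(\D)$, then $U_w=T(U_{\bar w})$.
\end{lemma}

\begin{proof}
For $b\in C_c^\infty(\D)$, the function
\[W(w)=\frac1\pi\int_\D\left(\frac{b(\zeta)}{w-\zeta}-\frac{w\,\overline{b(\zeta)}}{1-w\bar\zeta}\right)dA(\zeta)\]
is smooth on $\overline\D$, purely imaginary on the circle, and satisfies $W_{\bar w}=b$ and $W_w=Tb$. By density, every $b\in L^2(\D)$ admits a $W\in W^{1,2}(\D)$ with these derivatives and with $\Re W\in W^{1,2}_0(\D)$. Take $b=U_{\bar w}$. Then $U-W$ is holomorphic and its real part belongs to $W^{1,2}_0(\D)$, so it is constant.
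\end{proof}

The last lemma gives two consequences of \eqref{eq:R}: a packing condition, and a bound for the set where $v$ lies far below its average.

\begin{lemma}\label{lem:R}
Let $\Sp$ be $\eta$-sparse and $v\in\mathcal R(\Sp,A)$. For every $P\in\Sp$ and $\delta>0$,
\begin{align}
\sum_{Q\in\Sp,\ Q\subseteq P}v(Q)&\le A\eta^{-s}v(P),\label{eq:pack}\\
v(\{x\in P:v(x)\le\delta v_P\})&\le(A^{1/s}\delta)^{1/k}\,v(P).\label{eq:small}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:R} we have $v(Q)\le A\eta^{-s}v(E_Q)$, and the sets $E_Q$ are disjoint. This proves \eqref{eq:pack}. Let $N$ be the set in \eqref{eq:small} and $y=v(N)/v(P)$. Then $y\le\delta|N|/|P|\le\delta(Ay)^{1/s}$, and hence $y^k\le A^{1/s}\delta$.
\end{proof}

\section{Proof of the main result}\label{sec:main}

We begin with the mixed inequality. Nothing is assumed in it about $v^2$, not even local integrability. Three steps of the argument are stated as claims, and their proofs are given after that of Theorem~\ref{thm:main}.

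\begin{proposition}\label{prop:mixed}
Let $\Sp$ be $\eta$-sparse and $v\in\mathcal R(\Sp,A)$. For all measurable sets $E$ and $F$ with $v^2(E),v^2(F)<\infty$,
\[\int_F\frac{\mathcal A_\Sp(\chi_Ev)}{v}\,v^2\le C\min\left\{v^2(E)^{1/q}v^2(F)^{1/p},\ v^2(E)^{1/p}v^2(F)^{1/q}\right\},\]
where $C$ depends only on $k$, $\eta$ and $A$.
\end{proposition}

\begin{proof}
We may assume that $\Sp$ is finite. The left-hand side equals
\[I=\sum_{Q\in\Sp}\frac{v(E\cap Q)}{v(Q)}\,\frac{v(F\cap Q)}{v(Q)}\,v_Q\,v(Q).\]
This is symmetric in $E$ and $F$, so one of the two bounds is enough. For $j\ge0$ we define the classes
\[\Lambda_j(E)=\left\{Q\in\Sp:\ 2^{-j-1}<\frac{v(E\cap Q)}{v(Q)}\le2^{-j}\right\}.\]

\begin{claim}\label{cl:class}
For every $j\ge0$, $\displaystyle\sum_{Q\in\Lambda_j(E)}v_Q\,v(Q)\le C\,2^{jq}\,v^2(E)$.
\end{claim}

Applying the claim to both $E$ and $F$, we obtain
\[I\le C\sum_{\ell\ge0}2^{-\ell}\sum_{j\ge0}2^{-j}\min\left\{2^{jq}v^2(E),\ 2^{\ell q}v^2(F)\right\}.\]
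Since $q>1$, we have $\sum_{j\in\mathbb Z}2^{-j}\min\{2^{jq}\alpha,\beta\}\le C\alpha^{1/q}\beta^{1/p}$ for all $\alpha,\beta\ge0$; this is seen by splitting the sum where the two entries cross. As $q/p=k<1$, we conclude that
\[I\le C\,v^2(E)^{1/q}v^2(F)^{1/p}\sum_{\ell\ge0}2^{-\ell(1-k)}\le C\,v^2(E)^{1/q}v^2(F)^{1/p}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a measurable $\mu$, $|\mu|\le k$, such that $\mu f_z$ is the point nearest to $f_{\bar z}$ in the closed disc with center $0$ and radius $k|f_z|$. Then $|f_{\bar z}-\mu f_z|\le|h|$, so we may assume that \eqref{eq:B} holds.

Suppose first that $\Omega$ is bounded and convex. Take $\psi$ from Lemma~\ref{lem:convex}, and take $\Psi$ from (Q1) with $\Psi(0)=\psi(0)$. Then $\Psi=\psi\circ G$, where $G$ is a $K$-quasiconformal map of $\D$ onto itself fixing $0$. We extend $G$ to $\C$ by (Q3). On $\D$ we define
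\[v=J_\Psi^{1/2}=|\psi'\circ G|\,J_G^{1/2},\]
so that $v^2(F)=|\Psi(F)|$ for $F\subseteq\D$.

By (Q2), the function $U=f\circ\Psi$ satisfies the hypotheses of Lemma~\ref{lem:schwarz}. The chain rule and (Q1) give
\[U_{\bar w}=(f_z\circ\Psi)\Psi_{\bar w}+(f_{\bar z}\circ\Psi)\overline{\Psi_w}=(h\circ\Psi)\overline{\Psi_w}.\]
Hence $U_{\bar w}=gv$, with $|g|\le(1-k^2)^{-1/2}|h\circ\Psi|$. The smallest singular value of $D\Psi$ is at least $K^{-1/2}v$. Therefore, by Lemma~\ref{lem:schwarz},
\begin{equation}\label{eq:reduce}
|Df|\circ\Psi\le\sqrt K\,\frac{|DU|}{v}=\sqrt K\left(|g|+\frac{|T(gv)|}{v}\right).
\end{equation}
The weight $v$ has the property needed in Proposition~\ref{prop:mixed}.

\begin{claim}\label{cl:weight}
If $B$ is a disc with center in $\D$ and $E\subseteq B\cap\D$ is measurable, then
\[\left(\frac{|E|}{|B|}\right)^s\lesssim\frac{v(E)}{v(B\cap\D)}.\]
\end{claim}

This leads to the following bound for $T$.

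\begin{claim}\label{cl:T}
Let $E,F\subseteq\D$ with $v^2(F)\le t$. If $|\phi|\le\chi_E$, then
\[\int_F|T(\phi v)|\,v\lesssim t\,\Theta\left(\frac{v^2(E)}{t}\right).\]
\end{claim}

Fix $F\subseteq\D$ with $|\Psi(F)|\le t$, and let $E_j=\{2^j<|h\circ\Psi|\le2^{j+1}\}$. Then $|g|\lesssim2^j$ on $E_j$, and $v^2(E_j)\le|\{|h|>2^j\}|$. The series $\sum_jg\chi_{E_j}v$ converges to $gv$ in $L^2(\D)$, and $\chi_Fv\in L^2(\D)$. Thus \eqref{eq:reduce}, Claim~\ref{cl:T} and \eqref{eq:layer} yield
\begin{align*}
\int_{\Psi(F)}|Df|&\lesssim\int_{\Psi(F)}|h|+\sum_{j\in\mathbb Z}\int_F|T(g\chi_{E_j}v)|\,v\\
&\lesssim t\,h^{**}(t)+t\sum_{j\in\mathbb Z}2^j\,\Theta\left(\frac{|\{|h|>2^j\}|}{t}\right)\lesssim t\,\Cal h^*(t).
\end{align*}
Taking the supremum over $F$ gives \eqref{eq:main}.

Now let $\Omega=\C$. Choose $f_n\in C_c^\infty(\C)$ with $Df_n\to Df$ in $L^2$, and let $h_n=(f_n)_{\bar z}-\mu(f_n)_z$. Then $h_n\to h$ in $L^2$, and consequently $h_n^*\to h^*$ in $L^2$. The pair $(f_n,h_n)$ satisfies \eqref{eq:main}, by the previous case applied in a large disc. Since $q<2<p$, the Cauchy--Schwarz inequality gives $|\Cal H(t)|\lesssim t^{-1/2}\|H\|_{L^2}$. So both sides of \eqref{eq:main} pass to the limit.
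\end{proof}

We now prove the three claims.

\begin{proof}[Proof of Claim~\ref{cl:class}]
We sort the members of $\Lambda_j(E)$ by the size of the average of $v$. For $m\in\mathbb Z$, let
\[\Gamma_m=\{Q\in\Lambda_j(E):\ 2^m<v_Q\le2^{m+1}\}.\]
The maximal elements of $\Gamma_m$ will be our principal sets. They form a disjoint family $\mathcal P_m$, and by \eqref{eq:pack}
\begin{equation}\label{eq:princ}
\sum_{Q\in\Gamma_m}v_Q\,v(Q)\le C\,2^m\sum_{P\in\mathcal P_m}v(P).
\end{equation}

Put $\delta=A^{-1/s}2^{-(j+2)k}$ and let $P\in\mathcal P_m$. By \eqref{eq:small}, the part of $P$ where $v\le\delta v_P$ has $v$-measure at most $2^{-j-2}v(P)$. On the other hand, $v(E\cap P)>2^{-j-1}v(P)$. Since $v_P>2^m$, it follows that
\[v(P)\le2^{j+2}\,v\big(E\cap P\cap\{v>\delta2^m\}\big).\]
We insert this in \eqref{eq:princ} and add over $m$:
\[\sum_{Q\in\Lambda_j(E)}v_Q\,v(Q)\le C\,2^j\int_E\Big(\sum_{m:\ \delta2^m<v(x)}2^m\Big)v(x)\,dx\le C\,\frac{2^j}{\delta}\int_Ev^2.\]
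Finally, $2^j/\delta=C2^{j(1+k)}=C2^{jq}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:weight}]
Let $D\supseteq G(B)$ be the disc given by (Q4). Its center lies in $\D$, and its radius satisfies $R^2\lesssim|G(B)|$. Take $\kappa$ and $\{L_j\}$ from Lemma~\ref{lem:convex}.

The sets $B_j=B\cap G^{-1}(L_j)$ partition $B\cap\D$. By \eqref{eq:area} we have $|B_j|\lesssim2^{-j/K}|B|$, and also $v^2(B_j)\le|\psi(L_j)|$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:upper}
v(B\cap\D)\le\sum_{j\ge0}|B_j|^{1/2}|\psi(L_j)|^{1/2}\lesssim\kappa\,|B|^{1/2}|G(B)|^{1/2}\sum_{j\ge0}(j+1)2^{-j/(2K)}.
\end{equation}

For the lower bound, assume $|E|>0$. Choose $\lambda>0$ and $E_0\subset E$ with $|E_0|=|E|/2$, such that $J_G\le\lambda$ on $E_0$ and $J_G\ge\lambda$ on $E\setminus E_0$. By \eqref{eq:area},
\[\lambda|E|\ge|G(E_0)|\gtrsim|G(B)|\left(\frac{|E|}{|B|}\right)^K.\]
Since $v\ge\kappa\lambda^{1/2}$ on $E\setminus E_0$, we get
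\[v(E)\ge\frac\kappa2\,\lambda^{1/2}|E|\gtrsim\kappa\,|B|^{1/2}|G(B)|^{1/2}\left(\frac{|E|}{|B|}\right)^{(K+1)/2}.\]
Comparing this with \eqref{eq:upper} proves the claim.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:T}]
Let $\sigma(w)=w$ for $|w|<1$ and $\sigma(w)=1/\bar w$ for $|w|\ge1$. We extend $v$ outside $\D$ as $v\circ\sigma$.

We first check that \eqref{eq:R} holds, with $A\lesssim1$, on every Carleson box and on every square of side at most $1/4$ that meets $\D$. A Carleson box $Q$ lies in a disc $B$ centered in $\D$ with $|B|\lesssim|Q|$, so Claim~\ref{cl:weight} applies directly.

Now let $Q$ be one of the squares. The map $\sigma$ is $1$-Lipschitz and at most two-to-one, and $1/4\le|J_\sigma|\le1$ on $Q$. Let $B$ be a disc centered at a point of $Q\cap\D$ whose radius is twice the side of $Q$. Then $\sigma(Q)\subseteq B\cap\overline\D$, and for $N\subseteq Q$,
\[v(Q)\le5\,v(B\cap\D),\qquad v(N)\ge v(\sigma(N)),\qquad|\sigma(N)|\ge\frac{|N|}8.\]
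So \eqref{eq:R} follows from Claim~\ref{cl:weight} applied to $\sigma(N)$.

Since $T$ is bounded on $L^2(\D)$ and $v\in L^2(\D)$, we may replace $\phi$ by $\phi\chi_{\{v\le n\}}$ and let $n\to\infty$ at the end. We thus assume that $b=\phi v$ is bounded, and we apply (S1) and (S2).

In (S1), the squares that miss $\D$ contribute nothing. Those of side greater than $1/4$ contribute at most $C\int_\D|b|$ at each point, and on $\D$ this is bounded by a multiple of $\mathcal A_{\mathcal B_1}b$. Hence, on $\D$, $|Tb|$ is dominated by a sum of eleven operators $\mathcal A_\Sp(\chi_Ev)$, each with $v\in\mathcal R(\Sp,A)$ and $A\lesssim1$. By Proposition~\ref{prop:mixed} and the bound $v^2(F)\le t$,
\[\int_F|Tb|\,v\lesssim\min\left\{v^2(E)^{1/q}t^{1/p},\ v^2(E)^{1/p}t^{1/q}\right\}=t\,\Theta\left(\frac{v^2(E)}t\right).\qedhere\]
\end{proof}

The converse is a computation with the radial maps that are the usual extremals in this theory.

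\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Write $\Cal H=H_1+H_2$, where
\[H_1(t)=\int_0^1x^{1/q}H(tx)\frac{dx}x,\qquad H_2(t)=\int_1^\infty x^{1/p}H(tx)\frac{dx}x.\]
Both functions are nonincreasing, and they belong to $L^2(0,\infty)$ by Minkowski's inequality. They satisfy
\[tH_1'=H-\frac{H_1}q,\qquad tH_2'=-H-\frac{H_2}p.\]
We define
\[f_1(z)=\frac{\bar z}q\,H_1(\pi|z|^2),\qquad f_2(z)=\frac zq\,H_2(\pi|z|^2).\]

For a map $f=\varphi(\rho)e^{\pm i\theta}$ with $\varphi\ge0$, and for $\mu=-ke^{2i\theta}$, polar coordinates give
\[|f_{\bar z}-\mu f_z|=\frac q2\left|\varphi'\mp\frac{\varphi}{K\rho}\right|,\qquad|Df|=\max\left\{|\varphi'|,\frac\varphi\rho\right\}.\]
Since $2/q=1+1/K$ and $2/p=1-1/K$, the first expression equals $H(\pi\rho^2)$ for both $f_1$ and $f_2$. The second one shows that
\[\frac1q\,H_i(\pi|z|^2)\le|Df_i(z)|\lesssim(H_i+H)(\pi|z|^2).\]
Thus $Df_i\in L^2$, and $f_i\in W^{1,2}_{loc}(\C)$ because a point is removable for this class. Finally, $(Df_i)^*\ge H_i/q\ge H_i/2$.
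\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ri}]
The equivalence follows from Theorems~\ref{thm:main} and~\ref{thm:sharp}. Let $r\in\{q,p\}$.

For $H=\chi_{(0,1)}$ we have $\Cal H(t)\gtrsim t^{-1/q}$ for $t>1$, and $\Cal H(t)\gtrsim t^{-1/p}$ for $t<1/2$. So $\Cal H\notin L^{r,b}$ if $b<\infty$.

For $H(\tau)=\min\{\tau^{-1/r},n^{1/r}\}\chi_{(0,n)}(\tau)$ with $n\ge2$, we have $\|H\|_{L^{r,a}}\le C(\log n)^{1/a}$, whereas $\Cal H(1)\ge\log n$. This excludes $a>1$.
\end{proof}

\section{Applications: Meyers estimates and weakly quasiregular maps}\label{sec:appl}

The first proof uses the standard passage from an equation in divergence form to a first order system (see \cite{LN} and \cite[Chapter 16]{AIM}).

\begin{proof}[Proof of Theorem~\ref{thm:pde}]
We identify vectors with complex numbers, and write $\xi=\nabla u$ and $a=\mathbf a(x,\nabla u)$. The field $a-\mathbf g$ belongs to $L^2$ and is divergence free. As $\Omega$ is a simply connected Lipschitz domain, $a-\mathbf g=-i\nabla\tilde u$ for some real $\tilde u\in W^{1,2}(\Omega)$. When $V=W^{1,2}(\Omega)$ the normal trace of the field vanishes, and we can take $\tilde u\in W^{1,2}_0(\Omega)$; see \cite[Chapter I, \S3]{GR}.

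For $f=u+i\tilde u$ we have
\[2f_{\bar z}=\xi-a+\mathbf g,\qquad2\overline{f_z}=\xi+a-\mathbf g.\]
Since $K+1/K=2(1+k^2)/(1-k^2)$, condition \eqref{eq:ell} is equivalent to $|\xi-a|\le k|\xi+a|$. Therefore
\[|f_{\bar z}|\le k|f_z|+|\mathbf g|.\]
We apply Theorem~\ref{thm:main} to $f$ if $V=W_0^{1,2}(\Omega)$, and to $if$ otherwise. The result follows because $|\nabla u|\le|Df|$.
\end{proof}

For the second application we use the Lipschitz truncation of Acerbi and Fusco \cite{AF}. Its use for very weak solutions goes back to Lewis \cite{Lew}; see \cite{FZ} for quasiregular maps. Given $g\in W^{1,1}(\C)$ and $\lambda>0$, there are a Lipschitz function $g_\lambda$ and a set $E_\lambda$ such that $|Dg_\lambda|\le C\lambda$, $Dg_\lambda=Dg$ a.e. outside $E_\lambda$, and
\begin{equation}\label{eq:trunc}
|E_\lambda|\le\frac C\lambda\int_\C\left(|Dg|-\frac\lambda2\right)_+.
\end{equation}
In particular $Dg_\lambda\in L^1\cap L^\infty\subset L^2$.

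\begin{proof}[Proof of Theorem~\ref{thm:wqr}]
Write $f_{\bar z}=\mu f_z$ with $|\mu|\le k$, and set $\mu=0$ outside $\Omega$. Let $\varphi$ be a smooth function with $0\le\varphi\le1$, supported in a closed disc $B\subset\Omega$, and let $g=\varphi f$. By the Sobolev embedding, $h_1=|f||\nabla\varphi|$ belongs to $L^2$. Moreover,
\[h:=g_{\bar z}-\mu g_z\quad\text{satisfies}\quad|h|\le h_1,\qquad\text{and}\qquad|Dg|\le\chi_B|Df|+h_1.\]
Since $I-\mu S$ is invertible on $L^2$, there is a $\tilde g$ with $D\tilde g\in L^2$ and $\tilde g_{\bar z}-\mu\tilde g_z=h$. It suffices to show that $Dg=D\tilde g$.

Taking $\lambda=4t$ in \eqref{eq:trunc}, we get
\[\lambda^q|E_\lambda|\lesssim t^{q-1}\int_{B\cap\{|Df|>t\}}|Df|+t^{q-2}\|h_1\|_{L^2}^2.\]
By \eqref{eq:tail}, and because $q<2$, the right-hand side tends to $0$ along some sequence $\lambda\to\infty$.

The difference $g_\lambda-\tilde g$ has its gradient in $L^2$. It solves \eqref{eq:B} with a datum bounded by $(C\lambda+h_1)\chi_{E_\lambda}$. Thus \eqref{eq:ends} and H\"older's inequality give
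\[\|Dg_\lambda-D\tilde g\|_{L^{q,\infty}}\lesssim\lambda|E_\lambda|^{1/q}+\|h_1\|_{L^2}|E_\lambda|^{1/q-1/2},\]
which tends to $0$ along the same sequence. Since also $Dg_\lambda\to Dg$ in measure, we conclude that $Dg=D\tilde g\in L^2$.

It remains to check the two sufficient conditions. Let $I(t)$ be the integral in \eqref{eq:tail}, and let $d(t)=|B\cap\{|Df|>t\}|$. Then $I(t)=t\,d(t)+\int_t^\infty d$, which is $o(t^{1-q})$ if $d(t)=o(t^{-q})$. For the second condition, Fubini's theorem gives
\[\int_e^\infty t^{q-1}I(t)\,\frac{dt}{t\log t}\lesssim\int_B\frac{|Df|^q}{\log(e+|Df|)}<\infty.\]
This forces \eqref{eq:tail}, because $1/(t\log t)$ is not integrable at infinity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. \textbf{86} (1984), 125--145.

\bibitem{Ast} K. Astala, \emph{Area distortion of quasiconformal mappings}, Acta Math. \textbf{173} (1994), 37--60.

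\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi Jr., \emph{Convex integration and the $L^p$ theory of elliptic equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{7} (2008), 1--50.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem{AIS} K. Astala, T. Iwaniec and E. Saksman, \emph{Beltrami operators in the plane}, Duke Math. J. \textbf{107} (2001), 27--56.

\bibitem{Bek} D. B\'ekoll\'e, \emph{Projections sur des espaces de fonctions holomorphes dans des domaines plans}, Canad. J. Math. \textbf{38} (1986), 127--157.

\bibitem{BS} C. Bennett and R. Sharpley, \emph{Interpolation of operators}, Academic Press, 1988.

\bibitem{Berra} F. Berra, \emph{From $A_1$ to $A_\infty$: new mixed inequalities for certain maximal operators}, arXiv preprint, June 2020.

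\bibitem{Boj} B. Bojarski, \emph{Generalized solutions of a system of differential equations of first order and of elliptic type with discontinuous coefficients}, Mat. Sb. \textbf{43} (1957), 451--503.

\bibitem{CR} J. M. Conde-Alonso and G. Rey, \emph{A pointwise estimate for positive dyadic shifts and some applications}, Math. Ann. \textbf{365} (2016), 1111--1135.

\bibitem{CMP} D. Cruz-Uribe, J. M. Martell and C. P\'erez, \emph{Weighted weak-type inequalities and a conjecture of Sawyer}, Int. Math. Res. Not. (2005), 1849--1871.

\bibitem{FZ} D. Faraco and X. Zhong, \emph{A short proof of the self-improving regularity of quasiregular mappings}, Proc. Amer. Math. Soc. \textbf{134} (2006), 187--192.

\bibitem{Fr} S. J. Fromm, \emph{Potential space estimates for Green potentials in convex domains}, Proc. Amer. Math. Soc. \textbf{119} (1993), 225--233.

\bibitem{GR} V. Girault and P.-A. Raviart, \emph{Finite element methods for Navier--Stokes equations}, Springer, 1986.

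\bibitem{GSSW} A. W. Green, C. B. Stockdale, B. Sweeting and N. A. Wagner, \emph{Weak-type estimates for the Bergman projection on planar domains}, arXiv:2607.09642.

\bibitem{GW} A. W. Green and N. A. Wagner, \emph{Weighted estimates for the Bergman projection on planar domains}, arXiv:2309.15754.

\bibitem{KT} R. Kerman and A. Torchinsky, \emph{Integral inequalities with weights for the Hardy maximal function}, Studia Math. \textbf{71} (1982), 277--284.

\bibitem{LN} F. Leonetti and V. Nesi, \emph{Quasiconformal solutions to certain first order systems and the proof of a conjecture of G. W. Milton}, J. Math. Pures Appl. \textbf{76} (1997), 109--124.

\bibitem{LeN} A. K. Lerner and F. Nazarov, \emph{Intuitive dyadic calculus: the basics}, Expo. Math. \textbf{37} (2019), 225--265.

\bibitem{Lew} J. L. Lewis, \emph{On very weak solutions of certain elliptic systems}, Comm. Partial Differential Equations \textbf{18} (1993), 1515--1537.

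\bibitem{LOP} K. Li, S. Ombrosi and C. P\'erez, \emph{Proof of an extension of E. Sawyer's conjecture about weighted mixed weak-type estimates}, Math. Ann. \textbf{374} (2019), 907--929.

\bibitem{Mey} N. G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{17} (1963), 189--206.

\bibitem{PR} C. P\'erez and E. Roure-Perdices, \emph{Sawyer-type inequalities for Lorentz spaces}, arXiv:2003.04167.

\bibitem{PV} S. Petermichl and A. Volberg, \emph{Heating of the Ahlfors--Beurling operator: weakly quasiregular maps on the plane are quasiregular}, Duke Math. J. \textbf{112} (2002), 281--305.

\bibitem{Pom} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{PoR} S. Pott and M. C. Reguera, \emph{Sharp B\'ekoll\'e estimates for the Bergman projection}, J. Funct. Anal. \textbf{265} (2013), 3233--3244.

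\bibitem{Saw} E. Sawyer, \emph{A weighted weak type inequality for the maximal function}, Proc. Amer. Math. Soc. \textbf{93} (1985), 610--614.

\end{thebib liography}

\end{document}
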